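\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Question}{Question}
\newtheorem*{Question*}{Question}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\B{\mathbb{B}}
\def\inte{\operatorname{int}}

\begin{document}

\title[Locally maximal sets with interior]{Locally maximal hyperbolic sets with interior\\ that are not the whole manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fisher answered the following question positively for transitive sets and for surfaces.
\begin{Question*}
If a locally maximal hyperbolic set has nonempty interior, must it be the whole manifold?
\end{Question*}
We show that the answer is negative in general. Every closed connected manifold of dimension at least $6$ carries a $C^1$-open set of non-Anosov diffeomorphisms, each having a locally maximal hyperbolic set that contains a prescribed ball. All pairs of stable and unstable dimensions that are both at least $3$ occur. In particular, the zero volume theorem of Bowen and Ruelle fails without transitivity, even for $C^\infty$ maps. We also show that the answer is positive when one of the two bundles is one-dimensional, and therefore in dimension $3$.
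\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic sets have been a basic object of dynamics since the work of Anosov and Smale in the 1960s (see \cite{S}). A compact invariant set $\Lambda$ of a diffeomorphism $f$ of a closed manifold $M$ is \emph{hyperbolic} if there are a $Df$-invariant splitting $T_\Lambda M=E^s\oplus E^u$ and constants $C>0$, $\lambda<1$ such that
\[
\|Df^m|_{E^s}\|\le C\lambda^m,\qquad \|Df^{-m}|_{E^u}\|\le C\lambda^m\qquad(m\geq 0).
\]
When $\Lambda=M$, the map is \emph{Anosov}. Much of the theory needs one more property.

\begin{definition}
A hyperbolic set $\Lambda$ is \emph{locally maximal} if it has a neighborhood $V$ with $\Lambda=\bigcap_{m\in\Z}f^m(V)$.
\end{definition}

Alekseev asked whether every hyperbolic set can be slightly enlarged to a locally maximal one \cite[p.~272]{KH}. This is true for zero-dimensional sets \cite{A}. It is false in general, by examples of Crovisier \cite{C}, Fisher \cite{F1} and da Luz \cite{dL}; see \cite{FPT} for flows. These examples show how rigid local maximality is. A locally maximal set that contains a continuum is forced to spread, and for the linear maps of $\T^3$ studied in \cite{dL} it spreads over the whole torus. The strongest test of this rigidity is to start from an open set, or from a set of positive volume. From now on $M$ is connected.

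\begin{Question}\label{q1}
Is $M$ the only possible locally maximal hyperbolic set with nonempty interior?
\end{Question}

\begin{Question}\label{q2}
If $f$ is $C^2$, is $M$ the only possible locally maximal hyperbolic set with positive volume?
\end{Question}

Fisher \cite{F2} proved that the answer to Question \ref{q1} is positive if $\Lambda$ is transitive, and also if $M$ is a surface. The second result is an ingredient of da Luz's solution of Alekseev's problem for nonwandering sets on surfaces. Fisher also constructed proper hyperbolic sets with interior on surfaces, which therefore lie in no locally maximal one. The answer to Question \ref{q2} is positive if $\Lambda$ is transitive, by Bowen and Ruelle \cite{BR,B}, and also if $f$ preserves volume \cite{X}. As far as we know, both questions were open in every dimension greater than two. For the surrounding problems see Fisher's contribution to \cite[Section 13]{Ha}.

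In Sections \ref{sol}--\ref{glue} we answer both questions in the negative.

\begin{mainthm}\label{main1}
Let $u,s\geq3$, let $M$ be any closed connected manifold of dimension $u+s$, and let $K\subset M$ be a smoothly embedded closed ball of full dimension. There are a $C^\infty$ diffeomorphism $f$ of $M$, isotopic to the identity, and a $C^1$ neighborhood $\mathcal U$ of $f$ with the following property. No $g\in\mathcal U$ is Anosov, and every $g\in\mathcal U$ has a locally maximal hyperbolic set $\Lambda_g\supset K$ with $\dim E^u=u$ and $\dim E^s=s$.
\end{mainthm}

So there is no topological obstruction at all in dimension at least $6$. The theorem also bears on Smale's problem of whether Anosov diffeomorphisms are transitive. A counterexample to that problem would have an open set of orbits running from a repeller to an attractor, inside a locally maximal hyperbolic set. Theorem \ref{main1} shows that this configuration exists, so it cannot be excluded by hyperbolicity and local product structure alone. Our examples are not Anosov, and they do not settle Smale's problem.

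The set is the closure of the orbit of a single wandering block $X^u\times X^s$. The factor $X^u$ is a thickened torus $\T^{u-1}\times[0,1/3]$, regarded as a region of $\R^u$, and $X^s$ is similar. In the future, the interior of $X^u$ falls into a solenoid attractor, while its two boundary tori converge to two solenoids of saddle type. An orbit that starts slightly outside $X^u$ leaves these saddles on the wrong side and moves away from the set. This is what stops the spreading. The same happens to $X^s$ in the past. A saddle with one separatrix falling into an attractor already appears in \cite{F1}, where it is used to prevent local maximality. Here such saddles are used to produce it.

Some restriction on the dimensions is necessary. In Section \ref{codim} we extend Fisher's theorem on surfaces as follows.

\begin{mainthm}\label{main2}
Let $\Lambda$ be a locally maximal hyperbolic set of a $C^1$ diffeomorphism of a closed connected manifold $M$. If $E^s$ or $E^u$ has dimension at most one at some interior point of $\Lambda$, then $\Lambda=M$. In particular, Question \ref{q1} has a positive answer when $\dim M\le3$.
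\end{mainthm}

In that case $f$ is conjugate to a toral automorphism, by Franks and Newhouse \cite{Fr,N}. Theorem \ref{main2} also shows that, for a non-Anosov diffeomorphism in dimension $3$, no hyperbolic set with interior is contained in a locally maximal one. The two theorems determine what happens to the volume.

\begin{mainthm}\label{main3}
A locally maximal hyperbolic set of a $C^2$ diffeomorphism has positive volume if and only if it has nonempty interior. If $\dim M\le3$, every such set other than $M$ has zero volume. If $\dim M\geq6$, there are non-Anosov $C^\infty$ diffeomorphisms with locally maximal hyperbolic sets of volume arbitrarily close to that of $M$.
\end{mainthm}

One case is not decided here: the case where the smaller of the two bundles has dimension exactly $2$. Thus Questions \ref{q1} and \ref{q2} remain open in dimensions $4$ and $5$.

\section{Preliminaries}

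Let $\Lambda$ be a hyperbolic set. We write $W^s_\varepsilon$, $W^u_\varepsilon$ for the local stable and unstable manifolds, and $W^s$, $W^u$ for the global ones. For a subset $B$ we put $W^s(B)=\bigcup_{b\in B}W^s(b)$, and similarly for $W^u(B)$. If $x,y\in\Lambda$ are close, then $W^s_\varepsilon(x)\cap W^u_\varepsilon(y)$ is a single point $[x,y]$, which depends continuously on $(x,y)$. The set $\Lambda$ is locally maximal if and only if it has \emph{local product structure}, meaning that $[x,y]\in\Lambda$ for all sufficiently close $x,y\in\Lambda$.

A \emph{basic set} is a transitive locally maximal hyperbolic set. It is an \emph{attractor} if it contains the unstable manifolds of all its points, and a \emph{repeller} if it contains their stable manifolds. We use the following standard results; see \cite[Chapter 18]{KH} and \cite[Chapter 8]{Sh} for the first two.

\begin{theorem}[Persistence]\label{persist}
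Let $\Lambda$ be a locally maximal hyperbolic set of $f$. For $g$ close to $f$ in the $C^1$ topology there is a continuous injection $h_g:\Lambda\to M$ with $g\circ h_g=h_g\circ f$. Its image is a locally maximal hyperbolic set of $g$ with the same stable and unstable dimensions, and $h_g$ tends uniformly to the inclusion as $g\to f$.
\end{theorem}

\begin{theorem}[Spectral decomposition]\label{spectral}
A locally maximal hyperbolic set $\Lambda$ contains finitely many disjoint basic sets $B_i$ such that $\Lambda\subset\bigcup_iW^s(B_i)$ and $\Lambda\subset\bigcup_iW^u(B_i)$.
\end{theorem}

\begin{theorem}[{\cite[Lemma 4.9, Theorem 4.11]{B}, \cite{BR}}]\label{bowen}
Let $B$ be a basic set.
\begin{enumerate}
\item If $B$ contains a neighborhood of some $b\in B$ in $W^u(b)$, then $B$ is an attractor.
\item If $f$ is $C^2$ and $W^s(B)$ has positive volume, then $B$ is an attractor.
\end{enumerate}
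The symmetric statements hold for repellers.
\end{theorem}

We will also use this observation twice.

\begin{lemma}\label{open}
If a locally maximal hyperbolic set $\Lambda$ contains neighborhoods of $x$ in $W^s(x)$ and in $W^u(x)$, then $x\in\inte\Lambda$.
\end{lemma}

\begin{proof}
The map $(p,q)\mapsto[p,q]$, for $p\in W^u(x)$ and $q\in W^s(x)$ near $x$, is a continuous injection of an open ball of dimension $\dim M$ into $\Lambda$. Its image is open by invariance of domain.
\end{proof}

We write $\T=\R/\Z$, and $\B^k$ for the closed unit ball of $\R^k$. Embeddings and isotopies of compact sets are smooth and are understood to be defined on a neighborhood of the set. We need two facts from \cite[Chapter 8]{Hi}. By the \emph{isotopy extension theorem}, two isotopic embeddings of a compact set differ by a compactly supported diffeomorphism of the target, which is isotopic to the identity through such diffeomorphisms. By the \emph{disc theorem}, two embeddings of a compact convex body of $\R^n$ into a connected $n$-manifold are isotopic, provided they induce the same orientation when the manifold is orientable.

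\section{Solenoids in codimension two}\label{sol}

This section describes a known object: Smale's solenoid over $\T^k$, realized by a diffeomorphism of $\R^{k+2}$. Ding, Liu, Wang and Yao \cite{DLWY} proved that such a realization exists for every expanding map of $\T^k$. We need a particular embedding and only one expanding map, so we give a short proof. As in their paper, we treat one circle at a time.

Let $(\theta_1,\dots,\theta_k,y_1,y_2)$ be the coordinates of $\T^k\times\R^2$. For $1\le i\le k$ and $j\in\{1,2\}$, let $S_{ij}$ be the embedding that replaces the pair $(\theta_i,y_j)\in\T\times\R$ by
\[
(e^{y_j}\sin2\pi\theta_i,\ e^{y_j}\cos2\pi\theta_i)\in\R\times\R
\]
and leaves the other coordinates unchanged. It turns the $i$-th circle coordinate into a real coordinate. Composing one such map for each $i$, in any order and with any choices of $j$, gives an embedding $\T^k\times\R^2\to\R^{k+2}$. We call these embeddings \emph{standard}.

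\begin{lemma}\label{standard}
All standard embeddings are isotopic.
\end{lemma}

\begin{proof}
The maps $S_{i1}$ and $S_{i2}$ are conjugate by a quarter turn of the $y$-plane. Conjugating by the intermediate rotations gives an isotopy between them, so the choices of $j$ do not matter. If $i\neq i'$, then $S_{i1}$ and $S_{i'2}$ commute. Hence two consecutive circles can be interchanged, and the order does not matter either.
\end{proof}

\begin{proposition}\label{solenoid}
There is an embedding $\Psi:\T^k\times\B^2\to\T^k\times\inte\B^2$ of the form $\Psi(\theta,y)=(4\theta,\Psi_\theta(y))$, where each $\Psi_\theta$ is a similarity of ratio $16^{-k}$, such that $\iota\circ\Psi$ is isotopic to $\iota|_{\T^k\times\B^2}$ for every standard embedding $\iota$.
\end{proposition}

\begin{proof}
Identify the $y$-plane with $\C$. For $a\in\Z$, the formula
\[
\beta(\theta,y)=\bigl(2\theta,\ \tfrac12e^{2\pi i\theta}+\tfrac14e^{2\pi ia\theta}y\bigr)
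\]
defines an orientation preserving embedding of $\T\times\B^2$ into its interior. Let $S:\T\times\R^2\to\R^3$ be $S_{11}$ for $k=1$. The core of the solid torus $S\circ\beta$ is a $(2,\pm1)$ torus knot, so it is unknotted, as is the core of $S$. Changing $a$ by one changes the framing number of $S\circ\beta$ by one. We fix $a$ so that $S\circ\beta$ and $S$ have the same framing number. They are then isotopic embeddings of $\T\times\B^2$ in $\R^3$.

Let $\beta_i$ be the self-embedding of $\T^k\times\B^2$ that acts as $\beta$ on $(\theta_i,y)$ and fixes the other angles. Choose a standard embedding $\iota_i=\iota'\circ S_{i1}$ in which the $i$-th circle is treated first. Take the product of the isotopy above with the identity of $\T^{k-1}$ and compose it with $\iota'$. This shows that $\iota_i\circ\beta_i$ is isotopic to $\iota_i$. By Lemma \ref{standard}, $\iota\circ\beta_i$ is isotopic to $\iota$ for every standard $\iota$ and every $i$. So $\Psi=(\beta_1\circ\dots\circ\beta_k)^2$ has the required properties.
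\end{proof}

We now write $\theta=(x,t)\in\T^{k-1}\times\T$. We fix the standard embedding that uses $y_1$ for the circles of $x$ and $y_2$ for $t$. After reordering the coordinates of the target, it has the form
\begin{equation}\label{iota}
\iota(x,t,y_1,y_2)=\bigl(\kappa(x,y_1),\ e^{y_2+2\pi it}\bigr)\in\R^k\times\C,
\end{equation}
where $\kappa:\T^{k-1}\times\R\to\R^k$ is an embedding.

\section{Half of the example: a solenoid with two one-sided saddles}\label{half}

Fix $k\geq2$ and $\ell\geq3$, and let $n=k+\ell$. Write the points of $\T^k\times\R^\ell$ as $(x,t,y,z,w)$, with $y\in\R^2$, $z\in\R$ and $w\in\R^{\ell-3}$. The variable $w$ is absent if $\ell=3$. We call $z$ the \emph{height}, and we call the sets $\{(x,t)\}\times\R^\ell$ the \emph{fibers}. Using $\iota\times\mathrm{id}$, we regard $\T^k\times\R^\ell$ as an open subset of $\R^n$. Put
\[
N=\T^k\times\B^2\times[-1,3]\times\B^{\ell-3}.
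\]

Let $\delta=1/100$, and consider the arcs $I=[0,1/3]$ and $J=(-\delta,1/3+\delta)$ of $\T$. The endpoints of $I$ are fixed by $t\mapsto4t$. Let $\rho(t)$ be the distance from $t$ to $\{0,1/3\}$. We will use that
\begin{equation}\label{four}
\rho(t)\le2\delta\quad\Longrightarrow\quad \rho(4t)=4\rho(t),\ \text{ and }\ 4t\in I\iff t\in I .
\end{equation}
Choose a smooth function $\chi:\T\to[0,1]$ equal to $1$ where $\rho\le\delta$ and to $0$ where $\rho\geq2\delta$. Choose a smooth nondecreasing function $\psi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Define
\[
F(x,t,y,z,w)=\bigl(\Psi(x,t,y),\ h(t,z),\ w/2\bigr),\qquad h(t,z)=\frac z{20}+\chi(t)\psi(z).
\]
Since $\partial h/\partial z>0$, the map $F$ is an embedding of $N$ into $\inte N$. Its image lies in $\{z<3/2\}$.

Interpolating linearly in the last two components gives an isotopy from $F$ to $\Psi\times\mathrm{id}$. By Proposition \ref{solenoid}, $F$ is therefore isotopic in $\R^n$ to the inclusion of $N$. Hence
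\begin{equation}\label{extend}
\begin{gathered}
F\text{ extends to a compactly supported diffeomorphism of }\R^n,\\
\text{isotopic to the identity through such diffeomorphisms.}
\end{gathered}
\end{equation}

The map $F$ has a solenoid attractor at height $0$. It also has two solenoids of saddle type at height $20/19$, over $t=0$ and $t=1/3$. Each saddle has two sides, and we want to keep only the side that points into $I$. To do this, define the compact set
\[
Q=\{z\le\tfrac15\}\ \cup\ \{t\in I,\ z\geq1\}\ \cup\ \{t\in I,\ \rho(t)\geq3\delta\}\subset N
\]
and its relatively open neighborhood
\[
U=\{z<\tfrac14\}\ \cup\ \{t\in J,\ z>\tfrac34\}\ \cup\ \{t\in I,\ \rho(t)>2\delta\}\subset N .
\]

\begin{lemma}\label{isolate}
Let $p=(x,t,y,z,w)\in U$.
\begin{enumerate}
\item If $z<1/4$ or $t\in I$, then $F(p)\in Q$. In particular $F(Q)\subset Q$.
\item Otherwise, some forward iterate of $p$ lies outside $U$.
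\end{enumerate}
Consequently, the compact invariant set $\Lambda_\infty=\bigcap_{m\geq0}F^m(Q)$ contains every full orbit of $F$ that stays in $U$.
\end{lemma}

\begin{proof}
(1) If $z<1/4$ or $\rho(t)\geq2\delta$, then $h(t,z)=z/20\le3/20$, so $F(p)\in Q$. In the remaining case $t\in I$, $\rho(t)<2\delta$ and $z>3/4$. Then $4t\in I$ by \eqref{four}. If $\rho(t)\le\delta$, then $h(t,z)=1+z/20>1$. If $\rho(t)>\delta$, then $\rho(4t)>4\delta$. In both cases $F(p)\in Q$.

(2) Here $t\in J\setminus I$ and $z>3/4$, so $0<\rho(t)<\delta$. Therefore $h(t,z)>1$, $4t\notin I$ and $\rho(4t)=4\rho(t)$. If $F(p)$ belongs to $U$, it is again a point of this kind. This cannot continue forever, because $\rho$ is multiplied by $4$ at each step.

Finally, if a full orbit stays in $U$, none of its points is of the second kind. By (1) the whole orbit lies in $Q$, and hence in $\Lambda_\infty$.
\end{proof}

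Write tangent vectors as $(v,v')\in\R^k\times\R^\ell$, and call them \emph{vertical} when $v=0$. For $A>0$, let $\mathcal C_A$ be the cone $|v'|\le A|v|$.

\begin{lemma}\label{cones}
For every sufficiently large $A$, the following hold on $Q$.
\begin{enumerate}
\item $DF$ preserves the vertical vectors and contracts them by a factor at most $1/2$.
\item $DF$ preserves $\mathcal C_A$, and $|DF^m\xi|\geq4^m(1+A)^{-1}|\xi|$ for $\xi\in\mathcal C_A$ and $m\geq0$.
\item Over $\Lambda_\infty$ there is an invariant $k$-dimensional bundle contained in $\mathcal C_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
At every point of $Q$ we have $\chi(t)\psi'(z)=0$, so $\partial h/\partial z=1/20$. Thus on $Q$
\[
DF(v,v')=(4v,\ Pv+Dv'),\qquad \|D\|\le\tfrac12,\quad\|P\|\le c,
\]
for some constant $c$. This gives (1), and it gives (2) for $A\geq c$. The derivative sends the graph of a linear map $L:\R^k\to\R^\ell$ to the graph of $(P+DL)/4$. This operation is a contraction and preserves the condition $\|L\|\le A$. Since $F$ is a homeomorphism of $\Lambda_\infty$, it has a fixed point among the continuous sections over $\Lambda_\infty$, which proves (3).
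\end{proof}

The block will be placed near height $2$, over $\T^{k-1}\times I$. The torus $\T^{k-1}$ is essential in $N$. The next lemma shows that the block nevertheless lies in a box that misses $F(N)$, in a way compatible with the fibers. This will allow us to attach a past to it.

\begin{lemma}\label{box}
There are an identification of $\T^{k-1}\times\overline J$ with a region in $\inte\B^k$ and an embedding $j:\B^k\times\B^\ell\to\R^n\setminus F(N)$ such that
\begin{equation}\label{j}
j\bigl((x,t),b\bigr)=\bigl(x,\ t,\ (0,2,0)+b/10\bigr)
\end{equation}
for $(x,t)\in\T^{k-1}\times\overline J$ and $b\in\B^\ell$. Here $(0,2,0)\in\R^\ell$ is the point $y=0$, $z=2$, $w=0$.
\end{lemma}

\begin{proof}
Let $j_0$ be the embedding of $\T^{k-1}\times\overline J\times\B^\ell$ given by \eqref{j}. Its image lies in the half-space $H=\{z>3/2\}$ of $\R^n$, which misses $F(N)$. Its coordinates $(t,y_1)$ stay in a disc of radius less than $1/2$ centered at $(1/6,0)$, and this disc embeds in $\T\times\R$. Rotate the disc through a quarter turn. By \eqref{iota}, this gives an isotopy in $H$ from $j_0$ to
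\[
j_1\bigl((x,t),b\bigr)=\Bigl(\kappa(x,t-\tfrac16),\ e^{b_2/10+2\pi i(1/6-b_1/10)},\ 2+\tfrac{b_3}{10},\ \tfrac{b_4}{10},\dots,\tfrac{b_\ell}{10}\Bigr).
\]
Identify $(x,t)$ with $a=\kappa(x,t-\frac16)\in\R^k$. The first component of $j_1$ is then $a$, and the others depend only on $b$. So $j_1$ extends to an embedding of $\R^k\times\B^\ell$ in $H$. By isotopy extension there is a diffeomorphism $\Theta$ of $H$ with $\Theta\circ j_1=j_0$ on the domain of $j_0$. Let $j$ be the restriction of $\Theta\circ j_1$ to the product of a large ball of $\R^k$ with $\B^\ell$, and rescale that ball to $\B^k$.
\end{proof}

With this identification we put
\[
X_k=\T^{k-1}\times I\ \subset\ O_k=\T^{k-1}\times J\ \subset\ \inte\B^k .
\]
The set $X_k$ is compact and has nonempty interior in $\R^k$, and $O_k$ is open. By \eqref{j},
\begin{equation}\label{inside}
j(X_k\times\B^\ell)\subset Q,\qquad j(O_k\times\B^\ell)\subset U\cap\inte N .
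\end{equation}

\section{Proof of Theorem \ref{main1}: a proper locally maximal set with interior}\label{glue}

Let $u,s\geq3$ and $n=u+s$. We use the construction of Section \ref{half} twice. The objects for $(k,\ell)=(u,s)$ carry the sign $+$, and those for $(k,\ell)=(s,u)$ carry the sign $-$. Fix an open set $W\subset M$ diffeomorphic to $\R^n$, and embed the two copies of $\R^n$ as disjoint open subsets of $W$.

\begin{lemma}\label{global}
For a suitable choice of these embeddings, there is a $C^\infty$ diffeomorphism $f$ of $M$, isotopic to the identity and having a hyperbolic sink, such that
\begin{enumerate}
\item $f=F^+$ on $N^+$, and $f^{-1}=F^-$ on $N^-$;
\item $f(j^-(b,a))=j^+(a,b)$ for all $(a,b)\in\B^u\times\B^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the extensions given by \eqref{extend}. Let $f_0$ be $F^+$ on the first copy of $\R^n$, the inverse of $F^-$ on the second copy, and the identity elsewhere. It satisfies (1).

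Let $W'$ be the complement of $F^+(N^+)\cup N^-$ in $W$. We have removed disjoint compact tubular neighborhoods of two tori of codimension at least $3$, so $W'$ is connected. Consider the two embeddings
\[
(a,b)\mapsto f_0(j^-(b,a)),\qquad (a,b)\mapsto j^+(a,b)
\]
of $\B^u\times\B^s$. The second takes values in $W'$ by Lemma \ref{box}. So does the first, because the image of $j^-$ misses $F^-(N^-)=f_0^{-1}(N^-)$. After composing the embedding of the second copy of $\R^n$ with a reflection if necessary, the two embeddings induce the same orientation of $W$.

By the disc theorem and isotopy extension, some diffeomorphism $\Phi$, compactly supported in $W'$ and isotopic to the identity, carries the first embedding to the second. Then $f=\Phi\circ f_0$ satisfies (2). It still satisfies (1), because $\Phi$ is the identity on $F^+(N^+)\cup N^-$. Finally, $f$ is the identity on a nonempty open set, and we create a sink there by an isotopy supported in a small ball.
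\end{proof}

Define
\[
R^+=j^+(X_u\times X_s),\qquad R^-=j^-(X_s\times X_u)=f^{-1}(R^+),
\]
and
\[
\Lambda^\pm=\Lambda^\pm_\infty\cup\bigcup_{m\geq0}(F^\pm)^m(R^\pm),\qquad \Lambda=\Lambda^-\cup\Lambda^+ .
\]

\begin{theorem}\label{example}
The set $\Lambda$ is a locally maximal hyperbolic set of $f$, with $\dim E^u=u$ and with nonempty interior.
\end{theorem}

\begin{proof}
The set $\Lambda$ is the union of $\Lambda_\infty^-$, $\Lambda_\infty^+$ and the full orbit of $R^+$, so it is invariant. By \eqref{inside}, $R^\pm\subset Q^\pm$. The compact sets $(F^\pm)^m(Q^\pm)$ decrease to $\Lambda^\pm_\infty$, so $\Lambda^\pm$ is a compact subset of $Q^\pm$. The block $R^+$ has nonempty interior in $M$.

\smallskip
\emph{Hyperbolicity.} On $\Lambda_\infty^+$, let $E^s$ be the vertical bundle and let $E^u$ be the bundle of Lemma \ref{cones}(3). On $\Lambda_\infty^-$, exchange the two roles. On $R^+$ put
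\[
E^u=Dj^+(\R^u\times\{0\}),\qquad E^s=Dj^+(\{0\}\times\R^s),
\]
and extend this splitting to the orbit of $R^+$ by invariance.

By \eqref{j}, on $R^+$ the bundle $E^s$ is vertical in $N^+$, and $E^u$ is transverse to it. By Lemma \ref{global}(2) and \eqref{j}, on $R^-$ the bundle $E^u$ is vertical in $N^-$, and $E^s$ is transverse to it. By compactness, there is $A$ such that $E^u\subset\mathcal C_A$ on $R^+$ and $E^s\subset\mathcal C_A$ on $R^-$.

Lemma \ref{cones} now gives uniform exponential contraction of $E^s$ and expansion of $E^u$ along all orbit segments contained in $\Lambda^+$. Applied to $f^{-1}$, it gives the same along all segments contained in $\Lambda^-$. Any other orbit segment in $\Lambda$ consists of a segment in $\Lambda^-$, one step from $R^-$ to $R^+$, and a segment in $\Lambda^+$. So the estimates hold on all of $\Lambda$, with uniform constants.

\smallskip
\emph{Local maximality.} Put $O^+=j^+(O_u\times O_s)$ and $O^-=j^-(O_s\times O_u)$, so that $f(O^-)=O^+$. Let
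\[
V^\pm=O^\pm\cup\bigl(U^\pm\cap F^\pm(\inte N^\pm)\bigr),\qquad V=V^-\cup V^+ .
\]
We have $\Lambda^\pm\subset\inte N^\pm$ and $\Lambda^\pm=R^\pm\cup F^\pm(\Lambda^\pm)$. Hence $V$ is an open neighborhood of $\Lambda$. Moreover $V\cap N^\pm=V^\pm\subset U^\pm$, by \eqref{inside}. Let $(p_m)_{m\in\Z}$ be an orbit of $f$ contained in $V$. We must show that it lies in $\Lambda$.

Suppose first that the orbit meets $O^+$, say $p_0=j^+(a,b)$ with $a=(x,t)\in O_u$ and $b\in O_s$. The forward orbit of $p_0$ stays in $N^+$, and hence in $U^+$. The height of $p_0$ exceeds $3/4$, so Lemma \ref{isolate}(2) forces $t\in I$. That is, $a\in X_u$. In the same way, the backward orbit of $p_{-1}=j^-(b,a)$ stays in $U^-$, which forces $b\in X_s$. Therefore $p_0\in R^+$.

Suppose now that the orbit misses $O^+$, and hence also $O^-$. If $p_0\in V^+$, then $p_0\in F^+(N^+)$. So $p_{-1}\in N^+$, and thus $p_{-1}\in V^+$. By induction the whole orbit lies in $U^+$, and by Lemma \ref{isolate} it lies in $\Lambda_\infty^+$. If $p_0\in V^-$, the symmetric argument shows that the orbit lies in $\Lambda_\infty^-$.
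\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By the disc theorem, some diffeomorphism of $M$ maps $K$ into $\inte\Lambda$. After conjugating $f$, we may assume that $K\subset\inte\Lambda$. Every $g$ close to $f$ has a sink, so it is not Anosov. Let $\Lambda_g=h_g(\Lambda)$ be given by Theorem \ref{persist}.

There is $r>0$ such that, for every $p\in K$, the closed ball of radius $r$ around $p$ lies in $\Lambda$ and is the image of a round ball under the exponential map at $p$. If $h_g$ is uniformly close enough to the inclusion, then by Brouwer's theorem the image of this ball under $h_g$ contains $p$. Hence $K\subset\Lambda_g$ for all $g$ in a $C^1$ neighborhood of $f$.
\end{proof}

\section{In codimension one, a locally maximal set with interior is the whole manifold}\label{codim}

In this section we prove Theorems \ref{main2} and \ref{main3}. Throughout, $\Lambda$ is a locally maximal hyperbolic set. We first find a repeller, in the spirit of \cite{F2}. We then study its gaps. Lemmas \ref{finite} and \ref{periodic} are versions of the classical facts on boundary points due to Newhouse and Palis \cite{NP} and to Plykin \cite{P}. We include their proofs.

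\begin{lemma}\label{repeller}
Every nonempty open set $O\subset M$ contained in $\Lambda$ has a nonempty open subset contained in $W^u(B)$, for some repeller $B\subset\Lambda$.
\end{lemma}

\begin{proof}
Choose disjoint compact isolating neighborhoods $V_i$ of the basic sets of Theorem \ref{spectral}. The set $O$ is covered by the countably many closed sets
\[
\{y\in\Lambda:\ f^{-m}(y)\in V_i\text{ for all }m\geq m_0\}.
\]
By Baire's theorem, one of them contains a nonempty open set $O'\subset O$. Let $B=B_i$ be the corresponding basic set, so that $O'\subset W^u(B)$.

Take $y\in O'$ and a limit point $b\in B$ of its backward orbit. For large $m$ we have $W^s_\varepsilon(f^{-m}y)\subset f^{-m}(O')$. The iterates $f^l$ of this disc therefore lie in $V_i$ for all $l\le m-m_0$. Passing to the limit, the whole orbit of $W^s_{\varepsilon/2}(b)$ lies in $V_i$. So this disc is contained in $B$, and $B$ is a repeller by Theorem \ref{bowen}(1).
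\end{proof}

Until the end of Proposition \ref{countable}, $B\subset\Lambda$ is a repeller with $\dim E^u=1$ and $\dim E^s\geq1$. For $b\in B$, a \emph{gap at $b$} is a component of $W^u(b)\setminus B$, in the topology of the leaf, that has $b$ as an endpoint. It may have infinite length.

Orient $E^u$ continuously along a stable manifold $W^s(b)\subset B$. If $x,x'$ are close in this leaf, we can \emph{slide} the points $q\in\Lambda$ of a short unstable arc through $x$ to the points $[q,x']\in\Lambda\cap W^u(x')$. Sliding has the following properties.
\begin{itemize}
\item It sends $x$ to $x'$, and its inverse is sliding back.
\item It preserves membership and non-membership in $B$, because $B$ is a union of stable manifolds.
\item It preserves the order, because distinct points stay distinct as $x'$ moves continuously.
\end{itemize}
In particular, if one point of $W^s(b)$ has a gap on its positive side, then all points of $W^s(b)$ do. We fix $r>0$ so small that sliding is defined on unstable arcs of length $2r$.

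\begin{lemma}\label{finite}
The points of $B$ having a gap of length at least $r$ lie in finitely many local stable manifolds.
\end{lemma}

\begin{proof}
Cover $B$ by finitely many sets of very small diameter. Suppose that one of them contains three such points $b_1,b_2,b_3$ whose projections $[b_i,b_1]$ to $W^u_\varepsilon(b_1)$ are distinct. Let $b$ be the point whose projection lies between the other two. Slide the three projections along $W^s(b_1)$ to $W^u_\varepsilon(b)$. We obtain points of $B$ on both sides of $b$ at distance less than $r$, which is a contradiction. So in each set of the cover, the points in question lie in at most two local stable manifolds.
\end{proof}

\begin{lemma}\label{periodic}
If there is a gap at $b\in B$, then $W^s(b)$ contains a periodic point of $B$.
\end{lemma}

\begin{proof}
For large $m$, the point $f^m(b)$ has a gap of length at least $r$. By Lemma \ref{finite}, two of these points lie in the same stable manifold. So $f^l(b)\in W^s(b)$ for some $l\geq1$. The distances $d(f^{ml}b,f^{(m+1)l}b)$ then decay exponentially, and $f^{ml}(b)$ converges to a periodic point $p\in B$ with $b\in W^s(p)$.
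\end{proof}

The next proposition says that the gaps are too narrow to hold a block like the one of Section \ref{glue}.

\begin{proposition}\label{countable}
Let $G$ be a gap at a point $b\in B$ that is not periodic. Then $\Lambda\cap G$ is countable.
\end{proposition}

\begin{proof}
Let $p\neq b$ be the periodic point in $W^s(b)$. Replacing $f$ by a power, we may assume that $f$ fixes $p$, preserves the orientation of $E^u$ along $W^s(p)$, and preserves each component of $W^s(p)\setminus\{p\}$. Choose the orientation so that $G$ is on the positive side of $b$. Each $x\in W^s(p)$ has a gap $G(x)$ on its positive side, and $f(G(x))=G(f(x))$. Put $Z(x)=\Lambda\cap\overline{G(x)}$, with the closure taken in the leaf.

By Lemma \ref{finite}, $G(x)$ has length less than $r$ for all $x$ outside some compact ball of the leaf $W^s(p)$. The backward orbit of $b$ leaves every compact subset of this leaf. Replacing $b$ by a backward iterate, we may therefore assume that $f(b)$ is joined to $b$ by a path $\gamma$ in $W^s(p)$ that avoids the ball.

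For $x$ on $\gamma$, the set $Z(x)$ is a compact subset of a short arc, whose endpoints are $x$ and the next point of $B$. By the properties of sliding, $Z(x)$ slides onto $Z(x')$ whenever $x'$ is a nearby point of $\gamma$. Compose $f:Z(b)\to Z(f(b))$ with finitely many slides along $\gamma$. We obtain an increasing homeomorphism $\varphi:Z(b)\to Z(b)$. The point $\varphi(q)$ is reached from $f(q)$ by a fixed number of moves inside local stable manifolds. Hence there are $C>0$ and $\lambda<1$ such that
\begin{equation}\label{close}
d\bigl(f^m(\varphi(q)),f^{m+1}(q)\bigr)\le C\lambda^m\qquad(q\in Z(b),\ m\geq0).
\end{equation}

Fix $q\in Z(b)$. The sequence $q_i=\varphi^i(q)$ is monotone, so it converges to a point $c$. By \eqref{close},
\[
d\bigl(f^m(q_i),f^{m+i}(q)\bigr)\le\sum_{l=0}^{i-1}d\bigl(f^{m+l}(q_{i-l}),f^{m+l+1}(q_{i-l-1})\bigr)\le\frac{C\lambda^m}{1-\lambda}.
\]
Letting $i\to\infty$, we get, for every $m$,
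\[
\limsup_{i\to\infty}\,d\bigl(f^m(c),f^i(q)\bigr)\le\frac{C\lambda^m}{1-\lambda}.
\]
So the forward orbit of $q$ is a Cauchy sequence, and it converges to a fixed point of $f$ in $\Lambda$.

There are finitely many such fixed points $e$, and we have shown that
\[
Z(b)\subset\bigcup_e\bigcup_{m\geq0}f^{-m}\bigl(W^s_\varepsilon(e)\bigr).
\]
A local stable manifold meets a local unstable manifold in at most one point. So it meets the compact unstable arc $f^m(\overline{G(b)})$ in finitely many points. Hence $Z(b)$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The dimensions of the bundles are locally constant on $\Lambda$. Replacing $f$ by $f^{-1}$ if necessary, we find a nonempty open set $O\subset\Lambda$ on which $\dim E^u\le1$ and $\dim E^u\le\dim E^s$. By Lemma \ref{repeller}, we may assume that $O\subset W^u(B)$ for a repeller $B\subset\Lambda$.

If $B$ is also an attractor, then it is open by Lemma \ref{open}. In that case $M=B=\Lambda$, as required.

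Suppose that $B$ is not an attractor. By Theorem \ref{bowen}(1), $B$ has empty interior and $\dim E^u=1$. In particular $\dim M\geq2$. The unstable manifolds of the periodic points of $B$ are countably many $C^1$ curves. By Baire's theorem there is $y\in O$ that lies neither on these curves nor in $B$. The leaf $W^u(y)$ meets $B$, so $y$ belongs to a gap $G$ at some point $b\in B$. By the choice of $y$, the point $b$ is not periodic. Since $y$ is an interior point of $\Lambda$, the set $\Lambda\cap G$ contains an arc. This contradicts Proposition \ref{countable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
A set with interior has positive volume. Conversely, suppose that $f$ is $C^2$ and that $\Lambda$ has positive volume. By Theorem \ref{spectral}, there are basic sets $B,B'\subset\Lambda$ such that $\Lambda\cap W^s(B)\cap W^u(B')$ has positive volume. By Theorem \ref{bowen}(2), $B$ is an attractor and $B'$ is a repeller. Take $x$ in this intersection.

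For large $m$, the point $f^m(x)$ lies in $W^s_\varepsilon(a)$ and is close to $a$, for some $a\in B$. The map $q\mapsto[q,f^m(x)]$ sends a neighborhood of $a$ in $W^u(a)\subset\Lambda$ continuously and injectively into $\Lambda\cap W^u(f^m(x))$, and it sends $a$ to $f^m(x)$. By invariance of domain, $\Lambda$ contains a neighborhood of $f^m(x)$ in its unstable manifold. Hence it contains a neighborhood of $x$ in $W^u(x)$. Using $B'$ in the same way, it contains a neighborhood of $x$ in $W^s(x)$. By Lemma \ref{open}, $x\in\inte\Lambda$.

The statement for $\dim M\le3$ now follows from Theorem \ref{main2}. The statement for $\dim M\geq6$ follows from Theorem \ref{main1}, because a closed connected manifold contains embedded balls of volume arbitrarily close to its own.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} D.~V. Anosov, \emph{Extension of zero-dimensional hyperbolic sets to locally maximal ones}, Sb. Math. 201 (2010), 935--946.

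\bibitem{B} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975), 181--202.

\bibitem{C} S. Crovisier, \emph{Une remarque sur les ensembles hyperboliques localement maximaux}, C. R. Math. Acad. Sci. Paris 334 (2002), 401--404.

\bibitem{dL} A. da Luz, \emph{Hyperbolic sets that are not contained in a locally maximal one}, arXiv:1305.3567.

\bibitem{DLWY} F. Ding, Y. Liu, S. Wang and J. Yao, \emph{Extending $T^p$ automorphisms over $\R^{p+2}$ and realizing DE attractors}, arXiv:0811.4032.

\bibitem{F1} T. Fisher, \emph{Hyperbolic sets that are not locally maximal}, Ergodic Theory Dynam. Systems 26 (2006), 1491--1509.

\bibitem{F2} T. Fisher, \emph{Hyperbolic sets with nonempty interior}, Discrete Contin. Dyn. Syst. 15 (2006), 433--446.

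\bibitem{FPT} T. Fisher, T. Petty and S. Tikhomirov, \emph{Nonlocally maximal and premaximal hyperbolic sets}, arXiv:1510.05933.

\bibitem{Fr} J. Franks, \emph{Anosov diffeomorphisms}, in Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem{Ha} B. Hasselblatt, \emph{Problems in dynamical systems and related topics}, MSRI Publications 54, Cambridge Univ. Press, 2007.

\bibitem{Hi} M.~W. Hirsch, \emph{Differential topology}, Graduate Texts in Math. 33, Springer, 1976.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem{N} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970), 761--770.

\bibitem{NP} S. Newhouse and J. Palis, \emph{Hyperbolic nonwandering sets on two-dimensional manifolds}, in Dynamical Systems (Salvador, 1971), Academic Press, 1973, 293--301.

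\bibitem{P} R.~V. Plykin, \emph{On the geometry of hyperbolic attractors of smooth cascades}, Russian Math. Surveys 39 (1984), no.~6, 85--131.

\bibitem{Sh} M. Shub, \emph{Global stability of dynamical systems}, Springer, 1987.

\bibitem{S} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967), 747--817.

\bibitem{X} Z. Xia, \emph{Hyperbolic invariant sets with positive measures}, arXiv:math/0503437.

\end{thebibliography}

\end{document}
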